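# The range of nonstable K₀-theory on exchange rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let V(R) be the monoid of isomorphism classes of finitely generated projective modules over a ring R. Wehrung constructed an exchange ring and a C\*-algebra of size ℵ₃ whose monoid is the positive cone of a dimension group, yet comes from no regular ring and no C\*-algebra of real rank 0. We prove the following.

1. Such examples, with index of nilpotence 2 and stable rank 1, exist in size ℵ₂. This bound is optimal.
2. Every interpolation group with order-unit, of any cardinality, is the ordered K₀-group of an exchange ring of stable rank 1.
3. Every conical commutative monoid with order-unit embeds into V(R) for some exchange ring R.

In particular, there is an exchange ring with R² ≅ R³ and R ≇ R². Hence the separativity problem has a negative answer for exchange rings.

## 1. Introduction

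Exchange rings include both von Neumann regular rings and C\*-algebras of real rank 0. How much larger is their nonstable K₀-theory? Wehrung [W11, Theorems 13.6 and 14.1] found a dimension group whose positive cone is realized by an exchange ring of cardinality ℵ₃, and by an ℵ₃-separable C\*-algebra of real rank 1, but by no member of the two smaller classes. We strengthen this result, and then show that exchange rings reach well beyond dimension groups.

**The optimal cardinality.** Theorem 4.2 states that *both of Wehrung's theorems hold with ℵ₂ in place of ℵ₃, and the obstruction applies to all C\*-algebras whose closed ideals are generated by projections.* This solves [W11, Problem 3]. Dimension groups of size ℵ₂ that avoid regular rings were known [W98a, W06], and the ranges of V on the two smaller classes were later shown to be anti-elementary [W19]. We know of no earlier example of size ℵ₂ that avoids real rank 0.

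**All interpolation groups.** Theorem 5.4 replaces Wehrung's particular group by an arbitrary one: *the ordered K₀-groups of unital exchange rings of stable rank 1 are exactly the interpolation groups with order-unit.* Perforation and torsion are allowed. For comparison, the theorem of Goodearl and Handelman [GH] realizes the dimension groups of size at most ℵ₁, by locally matricial algebras.

**Beyond cancellation.** Theorem 8.2 states that *every conical monoid with order-unit order-embeds into V(R) for an exchange ring R.* Ara, Goodearl, O'Meara and Pardo [AGOP] asked whether exchange rings are *separative*, that is, whether 2x = x+y = 2y implies x = y in V(R). See [Ar, AGOPP, ABCPV] for the history and recent status of this question. Corollary 8.3 gives a countable counterexample. We do not settle the corresponding questions for regular rings or for real rank 0.

Several ingredients come from earlier work.

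- Section 4 uses the cube of [W11], its two liftings, and an explicit version of the condensates of Gillibert and Wehrung [GW]. The use of Kuratowski's free set theorem follows [W98a].
- Section 5 uses King's semistability [Ki], with values in an ordered group. Its hulls are a form of the universal localizations studied by Schofield [Sc].
- Section 6 adapts Langton's elementary modifications of vector bundles [La].
- The flags of Section 7 were suggested by Schofield's description of projective modules over a universal localization [Sc]. The linearization used there is a classical device of Higman and Cohn.
- Theorem 8.2 starts from Bergman's universal algebras [Be]. Its counterpart for refinement monoids is due to Wehrung [W98b].

## 2. Organization of the paper

**Section 3** collects standard facts. **Section 4** constructs the examples of size ℵ₂, and **Section 5** realizes interpolation groups. These two sections are independent of each other and of the later ones.

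**Section 6** introduces homotopy of projective modules. **Section 7** adjoins to an algebra a universal solution of one instance of the exchange condition, and proves that projective modules which become isomorphic were already homotopic. **Section 8** iterates this step. **Section 9** lists open problems.

## 3. Basic notions about monoids and rings

Monoids are commutative. A monoid is *conical* if x+y = 0 implies x = 0. We write x ≤ y if y = x+z for some z. An *order-unit* is an element u such that every element lies below a multiple of u. Its *index* is the largest n such that nx ≤ u for some x ≠ 0. A homomorphism χ is a *pre-V-homomorphism* if every decomposition χ(c) = α+β is the image of a decomposition of c.

An *interpolation group* is a partially ordered abelian group in which, for nonempty finite sets X ≤ Y, there is z with X ≤ z ≤ Y. The positive cones of such groups are the cancellative conical refinement monoids. The positive cones of *dimension groups* are the direct limits of monoids (ℤ⁺)ⁿ; see [Go].

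Rings are unital, except possibly the ring B in Section 4. A ring R is an *exchange ring* if each a ∈ R admits an idempotent e ∈ aR with 1−e ∈ (1−a)R [Ni]. Then V(R) is a conical refinement monoid [AGOP], and R has stable rank 1 if and only if V(R) is cancellative [Yu, Theorem 9].

We also view V(R) as the monoid of classes of idempotent matrices, which covers nonunital rings. The functor V preserves finite products, direct limits and C\*-direct limits. We use two more facts [W11, Lemmas 4.2 and 4.3]:

- Every decomposition of [w] comes from an orthogonal decomposition of the idempotent w.
- If an idempotent q lies in the ideal generated by idempotents q₁,…,q_k, then [q] ≤ n∑[q_i] for some n.

## 4. An exchange ring and a C\*-algebra of size ℵ₂

Wehrung's cube (D_p), indexed by the subsets p of {0,1,2}, has ℤ⁺ at the bottom and top and (ℤ⁺)² elsewhere. The bottom arrows are n ↦ (n,n) and the top arrows are (m,n) ↦ m+n. The middle arrows are identities, except that $D_{\{1\}}\to D_{\{0,1\}}$ interchanges the coordinates. The order-units are the images of $1\in D_\varnothing$.

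By [W11, Propositions 11.3, 12.1 and 12.6, and their proofs], this cube with its order-units is the image under V of each of the following:

- a commutative cube of exchange subalgebras of M₂(K(t)), for any field K;
- a commutative cube of C\*-subalgebras of M₂(C[0,1]) of stable rank 1.

Fix a set Ω of cardinality ℵ₂. Let Ξ be the set of injections s from subsets of {0,1,2} into Ω. For X ⊆ Ω, let $s_X$ be the restriction of s to s⁻¹(X). Given a commutative cube (A_p) and a finite set X ⊆ Ω, put
$$A(X)=\prod_{s\in\Xi,\ \operatorname{rng}s\subseteq X}A_{\operatorname{dom}s}.$$
For X ⊆ Y, send m ∈ A(X) to the family whose coordinate at s is the image of $m(s_X)$ in $A_{\operatorname{dom}s}$. These maps form a direct system of embeddings.

Let M be the direct limit of the monoids D(X), with its order-unit u. It is the positive cone of a dimension group of cardinality ℵ₂, and u has index 2. An element of M is a family $(m(s))_{s\in\Xi}$ with a finite *support* X, meaning that m(s) is the image of $m(s_X)$ for all s.

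A C\*-algebra has the *ideal property* if each closed ideal is generated by its projections. Real rank 0 implies this property.

**Proposition 4.1.** *Let B be a regular ring or a C\*-algebra with the ideal property. There is no surjective pre-V-homomorphism χ: V(B) → M.*

*Proof.* Suppose that χ exists, and write μ(q) = χ([q]). Replacing B by a matrix ring, choose an idempotent w ∈ B with μ(w) = u. In the regular case, give each nonzero element of B norm 1. In both cases every closed ideal is generated by idempotents.

An idempotent q at distance less than 1 from an ideal I belongs to I. This is trivial in the regular case. In the C\*-case, the image of q modulo the closure of I is an idempotent of norm less than 1, hence zero. For x ∈ I close enough to q, the element qxq is then invertible in qBq, so q ∈ I.

For s ∈ Ξ, let $I_s$ be the closed ideal generated by the idempotents q with μ(q)(s) = 0. By the last paragraph and Section 3, every idempotent in $I_s$ satisfies this equation. Moreover, for idempotents p and p′,
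$$\mu(p)(s)=(1,0),\quad \mu(p')(s)=(0,1)\quad\Longrightarrow\quad pp',\,p'p\in I_s.\tag{4.1}$$
Indeed, both products lie in the intersection of the closed ideals generated by p and by p′. Each idempotent q in that intersection has μ(q)(s) below both (n,0) and (0,n) for some n, so μ(q)(s) = 0.

For ξ ∈ Ω, let $m_\xi\in D(\{\xi\})$ have coordinate 0 at the empty map and (1,0) at the other three maps. Choose an idempotent $p_\xi\le w$ with $\mu(p_\xi)=m_\xi$. For s with domain {i,j}, i < j, put
$$d_s=\begin{cases}p_{s(0)}-(w-p_{s(1)})&\text{if }\{i,j\}=\{0,1\},\\ p_{s(i)}-p_{s(j)}&\text{otherwise.}\end{cases}$$
In each case $d_s=p-p'$ with p, p′ ≤ w and μ(p)(s) = μ(p′)(s) = (1,0). Since p−p′ = p(w−p′) − (w−p)p′, (4.1) gives $d_s\in I_s$.

Choose a finite set $Q_s$ of idempotents of $I_s$ such that $d_s$ is at distance less than 1/3 from the ideal they generate. Choose a finite set F(s) ⊇ rng s that supports μ(q) for all $q\in Q_s$.

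Kuratowski's theorem [Ku] says that if a finite set Φ(P) ⊆ Ω is assigned to each two-element set P ⊆ Ω, then some three-element set H satisfies ξ ∉ Φ(H∖{ξ}) for all ξ ∈ H. Apply it with Φ(P) the union of the sets F(s) such that rng s = P. Let t: {0,1,2} → H be a bijection.

Each restriction s of t to two points satisfies $t_{F(s)}=s$. Thus μ(q)(t) = 0 for $q\in Q_s$, and $d_s$ is at distance less than 1/3 from $I_t$. Now
$$d_{t|\{0,1\}}+d_{t|\{0,2\}}-d_{t|\{1,2\}}=2p_{t(0)}-w.$$
This element, and hence its square w, is at distance less than 1 from $I_t$. So $w\in I_t$, contradicting u(t) = 2. ∎

**Theorem 4.2.** *Let K be a field. There are an exchange K-algebra R of cardinality ℵ₂ + card K, and a unital C\*-algebra E of density ℵ₂ and real rank 1, such that:*

1. *R and E have index of nilpotence 2 and stable rank 1;*
2. *V(R) ≅ V(E) is the positive cone of a dimension group with order-unit of index 2;*
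3. *this monoid is not the image of V(B) under a pre-V-homomorphism, for any regular ring B or any C\*-algebra B with the ideal property.*

*Proof.* Apply the construction A(X) to the two lifted cubes. Let R be the direct limit for the first and E the C\*-direct limit for the second. They have the stated sizes, and V(R) ≅ V(E) ≅ M. Proposition 4.1 gives (3).

The exchange property and stable rank 1 pass to finite products and direct limits, and stable rank 1 passes to C\*-direct limits. Taking coordinates embeds R and E into products of copies of M₂(K(t)) and M₂(C[0,1]), respectively. Hence their index of nilpotence is at most 2. It equals 2 because u has index 2, which gives a copy of the 2×2 matrix units. Finally, E has real rank at most 1 by [BP, Proposition 1.2], and real rank 0 is excluded by (3). ∎

The bound is optimal. A ring of cardinality at most ℵ₁, or a C\*-algebra of density at most ℵ₁, has a monoid of size at most ℵ₁. Dimension groups of that size are realized both by locally matricial algebras and by AF algebras; see [GH, Theorem 1.5] and [W11, Section 15].

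## 5. Every interpolation group comes from an exchange ring

Fix a field K and an interpolation group G with order-unit u ≠ 0. Form a quiver with a vertex o and, for each g > 0 in G, countably infinitely many vertices i with *label* $g_i=g$. There are countably infinitely many arrows from o to each i. They span a vector space $E_i$.

A representation Z consists of vector spaces $Z_o$, $Z_i$ and linear maps $z_i:Z_o\otimes E_i\to Z_i$. Let A be the projective representation with $A_o=K$ and $A_i=E_i$. Let $P_i$ be the simple projective representation at i. For a subspace $U\subseteq Z_o$, let ⟨U⟩ be the subrepresentation it generates. The quotient $Z/\langle Z_o\rangle$ is a direct sum of copies of the $P_i$.

Call Z *small* if it is finitely presented. Equivalently, $Z_o$ and the kernel and cokernel of $\bigoplus z_i$ are finite-dimensional. Small representations are closed under kernels, cokernels, extensions and finitely generated subrepresentations. A small Z has a resolution of length one by finitely generated projectives, so Hom(Z,−) and Ext¹(Z,−) commute with directed unions. The function
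$$\mu(Z)=(\dim Z_o)\,u+\sum_i(\dim\operatorname{coker}z_i-\dim\ker z_i)\,g_i$$
is additive on short exact sequences of small representations.

Let Σ consist of the small Z such that μ(Z) = 0 and μ(Z′) ≥ 0 for all small Z′ ⊆ Z. It is closed under extensions. For a morphism in Σ, the kernel and image have nonnegative values with sum zero. Hence Σ is also closed under kernels, images and cokernels.

Every Z ∈ Σ is generated by $Z_o$, since otherwise $\mu\langle Z_o\rangle<0$. Thus objects of the abelian category Σ have finite length. Also Hom(Σ,P_i) = 0. Nonzero small subrepresentations of Aⁿ have strictly positive value, so Hom(Σ,A) = 0.

The class of directed unions of objects of Σ is closed under directed unions, direct summands, quotients by subobjects in Σ, and extensions. For summands, use closure of Σ under images. For extensions, pull back to a quotient in Σ and use continuity of Ext¹.

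Call Y ⊆ Y′ *dense* if Y′/Y is in this class. Call C *closed* if Hom(Σ,C) = Ext¹(Σ,C) = 0. A morphism into a closed representation extends uniquely along a dense inclusion.

**Lemma 5.1.** *If Hom(Σ,Y) = 0, then Y is dense in a closed representation Ŷ, unique up to isomorphism over Y.*

*Proof.* Let T be simple in Σ and let 0 → Y → Y′ → T → 0 be nonsplit. Then Hom(Σ,Y′) = 0. Otherwise some simple object of Σ would map nontrivially to Y′, hence isomorphically to T, splitting the sequence.

Run through all classes in Ext¹(T,Y), for all simple T. Whenever the image of a class is still nonzero, pass to the corresponding extension, which kills it. Take unions at limit stages, and repeat the whole procedure ω times. The union is closed and contains Y densely. Uniqueness follows from the extension property. ∎

Put S = End(Â). Then V(S) is the monoid of isomorphism classes of direct summands of the powers Âⁿ. For a small Z ⊆ Âⁿ, the quotient Z/(Z∩Aⁿ) embeds in an object of Σ. Therefore
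$$\mu(Z)\ge0,\qquad\text{and}\qquad \mu(Z)\ge nu\ \text{ if }Z\supseteq A^n.\tag{5.1}$$

**Lemma 5.2.** *Every summand C of Âⁿ has a dense small subrepresentation Y generated by $Y_o$. The rule [C] ↦ μ(Y) defines a homomorphism μ: V(S) → G⁺.*

*Proof.* Let C be the image of an idempotent e. Choose Z ⊇ Aⁿ + eAⁿ and Z′ ⊇ Z + eZ inside Âⁿ, with Z/Aⁿ and Z′/Aⁿ in Σ. Then e induces a morphism Z/Aⁿ → Z′/Z in Σ. Its kernel is Z″/Aⁿ, where Z″ = Z∩e⁻¹Z. So Z″ is small, dense, generated at o, and invariant under e. Take Y = eZ″.

Let Y₁ and Y₂ be small and dense in C. Choose Y₃ ⊇ Y₁+Y₂ with Y₃/Y₁ ∈ Σ. Since Y₃/Y₂ embeds in an object of Σ, we get μ(Y₁) = μ(Y₃) ≥ μ(Y₂). Symmetry gives equality. Additivity is clear. ∎

**Lemma 5.3.** *Let Y be small, let U₁,…,U_r be subspaces of $Y_o$, and let h₁,…,h_r ∈ G⁺ have sum μ(Y). Suppose that*
$$\mu\langle U\rangle\ge\sum_{k:\,U_k\subseteq U}h_k\quad\text{for every subspace }U\subseteq Y_o.\tag{5.2}$$
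*Then there is a monomorphism $\bigoplus Q_k\to Y$, with cokernel in Σ, that sends each $Q_k$ into $\langle U_k\rangle$. Here $Q_k=0$ if $h_k=0$. Otherwise $Q_k=P_{i_k}$, where the $i_k$ are any distinct vertices with labels $h_k$ outside a finite set depending on Y.*

*Proof.* Discard the indices with $h_k=0$. The remaining $U_k$ are nonzero, by (5.2) with U = 0. Choose $i_k$ among the vertices where $Y_o\otimes E_i\to Y_i$ is bijective.

Send a generator of $Q_k$ to $t_k=\sum_j n_j\otimes\varepsilon_j$, where $(n_j)$ is a basis of $U_k$ and the $\varepsilon_j$ are distinct arrows to $i_k$. This defines a monomorphism, and $t_k\in\langle U\rangle$ if and only if $U_k\subseteq U$.

Let a small Z ⊆ Y contain every $t_k$, and put $U=Z_o$. Then Z/⟨U⟩ has $Q_k$ as a summand whenever $U_k\not\subseteq U$. With (5.2), this gives μ(Z) ≥ ∑h_k. So the cokernel lies in Σ. ∎

**Theorem 5.4.** *For every field K and every interpolation group G with order-unit u, there is an exchange K-algebra S of stable rank 1 with (V(S),[S]) ≅ (G⁺,u).*

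*Proof.* We may assume u ≠ 0 and use the algebra S above.

*The map μ is injective.* Let C and Y be as in Lemma 5.2. By (5.1), Lemma 5.3 applies with r = 1 and $U_1=Y_o$. If μ(C) = 0 it gives C = 0. Otherwise it gives $C\cong\hat P_i$ for all but finitely many i with label μ(C). So μ(C) determines C.

*The map μ is surjective.* For 0 ≤ g ≤ u, apply Lemma 5.3 to Y = A, with $U_1=U_2=A_o$ and (h₁,h₂) = (g,u−g). This gives $\hat A\cong\hat Q_1\oplus\hat Q_2$ with $\mu(\hat Q_1)=g$. By Riesz decomposition, such elements g generate G⁺.

*S is an exchange ring.* Let a ∈ S and b = 1−a. Choose Y ⊆ Â containing A + aA, with Y/A ∈ Σ. Put $U_1=aA_o$ and $U_2=bA_o$. If subspaces U and U′ of $Y_o$ contain U₁ and U₂ respectively, then ⟨U⟩+⟨U′⟩ ⊇ A. By (5.1),
$$\mu\langle U\rangle+\mu\langle U'\rangle=\mu(\langle U\rangle+\langle U'\rangle)+\mu(\langle U\rangle\cap\langle U'\rangle)\ge u.$$

There are only finitely many values μ⟨U⟩. Indeed, each has the form $(\dim U)u-\sum k_ig_i$ with $0\le k_i\le\dim\ker(Y_o\otimes E_i\to Y_i)$. Interpolation therefore gives h ∈ G with
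$$u-\mu\langle U'\rangle\le h\le\mu\langle U\rangle\qquad(U\supseteq U_1,\ U'\supseteq U_2).$$
Taking $U=U'=Y_o$ shows that 0 ≤ h ≤ u. These inequalities and (5.1) give (5.2) for (h₁,h₂) = (h,u−h).

Lemma 5.3 now gives a dense embedding Q₁⊕Q₂ → Â that sends Q₁ into aA and Q₂ into bA. By projectivity it has the form (ax,by), with x: Q₁ → A and y: Q₂ → A. Its extension $(a\hat x,b\hat y):\hat Q_1\oplus\hat Q_2\to\hat A$ is an isomorphism. Let x′ and y′ be the components of the inverse. Then $e=a\hat xx'\in aS$ is idempotent, and $1-e=b\hat yy'\in bS$.

Finally, S has stable rank 1 because V(S) is cancellative. ∎

By Section 3, no other monoid comes from a unital exchange ring of stable rank 1.

## 6. Homotopies of projective modules

From now on, *projective* means finitely generated projective, and modules are right modules unless stated otherwise. A ring is *semihereditary* if finitely generated submodules of projective modules are projective.

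Let R be a K-algebra and λ a central indeterminate. Put F = K(λ) and $R_F=R\otimes_KF$. For an R[λ]-module C and t ∈ K, put $C_t=C/(\lambda-t)C$ and $C_F=C\otimes_{K[\lambda]}F$.

**Definition 6.1.** A *homotopy* over R is a projective R[λ]-module H whose class in K₀(R[λ]) comes from K₀(R). Let ≈ be the equivalence relation on V(R) generated by H₀ ≈ H₁, for all homotopies H.

This is a monoid congruence, and homotopic modules have the same class in K₀(R). Substituting tλ for λ shows that $H_0\approx H_t$ for every t ∈ K.

For projective R-modules X and Y, the kernel of an epimorphism X[λ] → Y[λ] is a homotopy. Its fibres are the kernels of the specialized maps.

**Lemma 6.2.** *Let K be algebraically closed and R semihereditary. Let p: C → D be a map of projective R[λ]-modules such that $p_F$ is onto. Then C′ = ker p ⊕ D is projective, [C′] = [C] in K₀(R[λ]), and $C'_t\cong C_t$ for all t ∈ K.*

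*Proof.* There is a monic q ∈ K[λ] with qD ⊆ pC. We use induction on its degree. If q = 1, then C′ ≅ C.

Otherwise write q = (λ−s)q₁. The image U of $C\to D_s$ is a projective R-module. Let C¹ be the kernel of C → U. Schanuel's lemma, applied with the resolution 0 → U[λ] → U[λ] → U → 0, gives
$$C^1\oplus U[\lambda]\cong C\oplus U[\lambda].$$
So C¹ is projective and has the same class as C.

For t ≠ s we have $C^1_t\cong C_t$, since λ−t acts invertibly on U. At s there is an exact sequence
$$0\to U\to C^1_s\to C_s\to U\to0.$$
It gives $C^1_s\cong U\oplus\ker(C_s\to U)\cong C_s$. The map (λ−s)⁻¹p: C¹ → D has the same kernel as p, and its image contains q₁D. Apply the induction hypothesis to it. ∎

**Corollary 6.3.** *Let K be algebraically closed and R semihereditary.*

1. *If projective R[λ]-modules C and D satisfy $C_F\cong D_F$, then $C_t\cong D_t$ for all t ∈ K.*
2. *If the class of a projective $R_F$-module Z comes from K₀(R), then $Z\cong H_F$ for a homotopy H over R.*

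*Proof.* For (1), clear denominators in an isomorphism. This gives a map p as in Lemma 6.2 with zero kernel. For (2), write Z as the kernel of an epimorphism X⊗F → Y⊗F, with X and Y projective over R. Clear denominators to get p: X[λ] → Y[λ], and take H = ker p. ∎

A K-algebra R is *quasi-free* if every K-algebra homomorphism R → B/I with I² = 0 lifts to B. This property is preserved by extending the ground field. Quasi-free algebras are hereditary, hence semihereditary [CQ, Sections 3 and 5]. This holds over any field: the lifting property makes the kernel of multiplication R⊗R → R a summand of a free bimodule, and tensoring gives every module a projective resolution of length one.

## 7. Adjoining one exchange

In this section K is any field and R is a K-algebra. Fix a ∈ R and put b = 1−a. Let R′ be the K-algebra obtained from R by freely adjoining x and y subject to
$$ax+by=1,\qquad xby=0,\qquad yax=0.\tag{7.1}$$
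Put e = ax and f = by. Then e+f = 1, x = xe and y = yf, so e and f are complementary idempotents.

**Lemma 7.1.** *If R is quasi-free, so is R′.*

*Proof.* Given R′ → B/I with I² = 0, first lift its restriction to R. Lift the image of e to an idempotent ε. Lift the images of x and y to x₁ ∈ Bε and y₁ ∈ B(1−ε). Then c = ax₁+by₁ ∈ 1+I is invertible, ax₁ = cε, and by₁ = c(1−ε). Hence x₁c⁻¹ and y₁c⁻¹ satisfy (7.1). ∎

**Lemma 7.2.** *Let E be a left R-module. Let $(\xi_i)$ and $(\eta_j)$ be finite, possibly empty, families in E such that the $a\xi_i$ and $b\eta_j$ together are K-linearly independent. Then the action of R extends to R′, with $xa\xi_i=\xi_i$ and $yb\eta_j=\eta_j$.*

*Proof.* Since E = aE+bE, the given family extends to a basis consisting of vectors aξ and vectors bη. On this basis put x(aξ) = ξ, x(bη) = 0, y(aξ) = 0 and y(bη) = η. The relations (7.1) hold on each basis vector. ∎

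Thus every left R-module is the restriction of an R′-module. This has two consequences.

- If $Z\otimes_RR'=0$, then Z = 0.
- Let ι be a map of projective R-modules such that ι⊗R′ is left invertible. Then ι is a pure monomorphism with finitely presented cokernel, so it is left invertible.

*For the rest of this section R is semihereditary.*

### Triples and flags

A *triple* τ = (N,U,W) consists of a projective R-module N, finite-dimensional K-spaces U and W, and K-linear maps φ: U → N and ψ: W → N. A morphism consists of an R-linear map and two K-linear maps commuting with φ and ψ. Kernels and images are taken componentwise. They are triples because R is semihereditary.

Associate with τ the map
$$j_\tau:(U\otimes_KeR')\oplus(W\otimes_KfR')\longrightarrow N\otimes_RR'$$
given by v⊗r ↦ φ(v)⊗xr on the first summand and w⊗r ↦ ψ(w)⊗yr on the second. Let L(τ) be its cokernel. Call τ *split* if $j_\tau$ is left invertible.

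A subtriple σ of a split triple τ is split, since the restriction of $j_\tau$ to a direct summand factors through $j_\sigma$. If 0 → σ → τ → ρ → 0 is exact and ρ is split, the snake lemma gives
$$L(\tau)\cong L(\sigma)\oplus L(\rho).\tag{7.2}$$

Let T = (R,K,K), with φ(1) = a and ψ(1) = b. Then $j_T$ is the canonical isomorphism eR′⊕fR′ → R′. So T is split and L(T) = 0. The subtriples of T are
$$(I,0,0),\qquad (I,K,0)\text{ with }a\in I,\qquad (J,0,K)\text{ with }b\in J,\qquad T,$$
where I and J are finitely generated right ideals.

If a ∈ I and b ∈ J, addition gives an epimorphism (I,K,0)⊕(J,0,K) → T with kernel isomorphic to (I∩J,0,0). In particular I∩J is projective, and
$$L(I,K,0)\oplus L(J,0,K)\cong(I\cap J)\otimes_RR'.\tag{7.3}$$

A *flag* of τ is a chain τ = τ₀ ⊇ … ⊇ τ_n = 0, together with morphisms $\pi_k:\tau_{k-1}\to T$ with kernels $\tau_k$. Its *pieces* are the images of the $\pi_k$.

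**Lemma 7.3.** *Every split triple has a flag.*

*Proof.* If U = W = 0, embed N in Rⁿ and use the coordinate maps. Otherwise it suffices, by induction on dim U + dim W, to find a morphism τ → T that is nonzero on U⊕W.

Choose bases $(v_i)$ of U and $(w_j)$ of W. Let E be the left R-module with generators $\xi_i,\eta_j$ and relations
$$\sum_i\pi(\varphi v_i)\,\xi_i+\sum_j\pi(\psi w_j)\,\eta_j=0\qquad(\pi\in\operatorname{Hom}_R(N,R)).$$
These relators form a submodule of the free module on the generators. The dual basis lemma gives $\sum\varphi v_i\otimes\xi_i+\sum\psi w_j\otimes\eta_j=0$ in $N\otimes_RE$.

Suppose that the $a\xi_i$ and $b\eta_j$ are linearly independent. Make E an R′-module by Lemma 7.2. Then $a\xi_i\in eE$ and $b\eta_j\in fE$, and $j_\tau\otimes_{R'}E$ kills the nonzero element
$$\Bigl(\sum v_i\otimes a\xi_i,\ \sum w_j\otimes b\eta_j\Bigr).$$
This is impossible, since τ is split.

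So some nontrivial K-linear combination $\sum\alpha_ia\xi_i+\sum\beta_jb\eta_j$ is a relator. This means that some π satisfies $\pi(\varphi v_i)=\alpha_ia$ and $\pi(\psi w_j)=\beta_jb$. Then (π,α,β) is the required morphism. ∎

### The value of a flag

By (7.2) and (7.3), a flag of a triple with dim U = dim W expresses L(τ) as a module induced from R. We now show that the resulting R-module is independent of all choices, up to homotopy.

For a finitely generated submodule N ⊆ R², let N¹ and N² be its two coordinate projections. Put N₁ = {r : (r,0) ∈ N} and N₂ = {r : (0,r) ∈ N}. Then N ≅ N₁⊕N² ≅ N₂⊕N¹.

**Lemma 7.4.** *If N ⊇ aR⊕aR, and J and J′ are finitely generated right ideals containing b, then*
$$(N_1\cap J)\oplus(N^2\cap J')\approx(N_2\cap J)\oplus(N^1\cap J').$$

*Proof.* The second projection maps N∩(J⊕J′) onto N²∩J′. Indeed, if (r,r′) ∈ N and r′ ∈ J′, then (br,r′) ∈ N∩(J⊕J′). The kernel is N₁∩J. So the left side is isomorphic to N∩(J⊕J′). Likewise the right side is isomorphic to γN∩(J⊕J′), where γ(r,r′) = (r′,−r).

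Since γ is a product of elementary matrices, there is Γ ∈ SL₂(K[λ]) with Γ(0) = 1 and Γ(1) = γ. Consider
$$N[\lambda]\oplus(J\oplus J')[\lambda]\to R[\lambda]^2,\qquad(n,m)\mapsto\Gamma n+m.$$
This map sends (aΓ⁻¹z, bz) to z, so it is onto. Its kernel is the required homotopy. ∎

Let 𝒲 be the direct sum of V(R)/≈ and the free commutative monoid on symbols $\mathbf p_I$ and $\mathbf q_J$. Here I and J range over the finitely generated right ideals containing a and b, respectively. Give $\mathbf p_I$ degree 1, $\mathbf q_J$ degree −1, and V(R)/≈ degree 0. On elements of degree zero, define
$$\operatorname{ev}\Bigl([X]+\sum_{k=1}^n(\mathbf p_{I_k}+\mathbf q_{J_k})\Bigr)=[X]+\sum_{k=1}^n[I_k\cap J_k]\ \in V(R)/{\approx}.$$
Lemma 7.4, with N = I⊕I′, shows that this does not depend on how the symbols are paired. Hence ev is well defined and additive.

Write ω ≡ ω′ if ω and ω′ have the same degree and ev(ω+ζ) = ev(ω′+ζ) for every ζ of the opposite degree. This is a congruence on 𝒲. In degree d ≥ 0 it suffices to test the sums ζ of d symbols $\mathbf q_J$.

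Define the *weight* of a subtriple of T by
$$\operatorname{wt}(I,0,0)=[I],\quad\operatorname{wt}(I,K,0)=\mathbf p_I,\quad\operatorname{wt}(J,0,K)=\mathbf q_J,\quad\operatorname{wt}T=0.$$
The weight of a flag is the sum of the weights of its pieces. Its degree is dim U − dim W.

**Lemma 7.5.** *For morphisms of triples π₁, π₂: ρ → T, put*
$$\omega(\pi_1,\pi_2)=\operatorname{wt}\pi_1(\rho)+\operatorname{wt}\pi_2(\ker\pi_1).$$
*Then ω(π₁,π₂) ≡ ω(π₂,π₁).*

*Proof.* Replace ρ by its image (N,U,W) in T⊕T. Then N ⊆ R², the spaces U and W lie in K², and N contains Ua and Wb. The modules underlying the two terms of ω(π₁,π₂) are N¹ and N₂. Up to the symmetry between a and b, there are three cases.

*Case 1: U∩W contains a vector c = (c₁,c₂) ≠ 0.* Then ρ contains the copy cT of T. Put δ = c₁π₂ − c₂π₁, which vanishes on cT.

If c₁ ≠ 0, then ρ = cT ⊕ ker π₁, so π₁(ρ) = T and π₂(ker π₁) = δ(ρ). If c₁ = 0, then π₁(ρ) = δ(ρ) and π₂(ker π₁) = T. Either way ω(π₁,π₂) = wt δ(ρ). The same holds with the indices exchanged.

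*Case 2: W = 0.* If U = 0, both weights equal [N]. If U = K², they are $\mathbf p_{N^1}+\mathbf p_{N_2}$ and $\mathbf p_{N^2}+\mathbf p_{N_1}$, and Lemma 7.4 applies.

Suppose that U = Kc is a line. We claim that $\operatorname{ev}(\omega(\pi_1,\pi_2)+\mathbf q_J)$ is the class of
$$C=\operatorname{coker}\bigl(R\to N\oplus J,\ 1\mapsto(ca,b)\bigr).$$
This suffices, because C does not depend on the order of the indices.

For a scalar κ ≠ 0 and a right ideal I ∋ a, the map 1 ↦ (κa,b) is a section of I⊕J → R, (i,j) ↦ κ⁻¹i+j. Its cokernel is therefore isomorphic to I∩J. If c₁ ≠ 0, it follows that C is an extension of N¹∩J by N₂. If c₁ = 0, it is an extension of N¹ by N₂∩J. Both extensions split, which proves the claim.

*Case 3: U and W are distinct lines.* Every linear form ℓ on K² defines a morphism ρ → T. For independent forms ℓ and ℓ′, the weight ω(ℓ,ℓ′) has degree zero and depends only on the line Kℓ. Denote its image under ev by ν(ℓ). We show that ν is constant.

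Change coordinates so that U = K(1,0) and W = K(0,1). Then I = N₁ contains a, J = N² contains b, and
$$\nu(0,1)=[I\cap J].$$
For t ≠ 0, the form (t,1) maps ρ onto T. Hence ν(t,1) is the class of
$$N(t)=\{(r,r')\in N:tr+r'=0\}.$$

Since J is projective, there is an R-linear map h: J → R with N = {(i+h(j), j) : i ∈ I, j ∈ J}. As (0,b) ∈ N, we have h(b) ∈ I. The map
$$(I\oplus J)[\lambda]\to R[\lambda],\qquad(i,j)\mapsto i+j+\lambda h(j)$$
sends (a−λh(b), b) to 1. So its kernel H is a homotopy.

We have H₀ ≅ I∩J. For t ≠ 0, the map (i,j) ↦ (t⁻¹i+h(j), j) is an isomorphism from $H_t$ onto N(t). Thus ν(t,1) = ν(0,1) for all t. By symmetry, ν(1,0) = ν(1,1). ∎

**Lemma 7.6.** *Any two flags of a triple have weights congruent under ≡.*

*Proof.* Let the flags be $(\tau_i)_{i\le m}$ and $(\sigma_j)_{j\le n}$. Each monotone lattice path from (0,0) to (m,n) gives a flag, formed by the triples $\tau_i\cap\sigma_j$ along the path and the restrictions of the given morphisms. By Lemma 7.5, moving the path across one square preserves its weight modulo ≡. The two extreme paths give the original flags, followed by zero pieces. ∎

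For a split triple τ with dim U = dim W, we may therefore define val(τ) ∈ V(R)/≈ by applying ev to the weight of any flag. By (7.2) and (7.3),
$$L(\tau)\cong Z\otimes_RR'\quad\text{for some projective }Z\text{ representing }\operatorname{val}(\tau).\tag{7.4}$$

**Proposition 7.7.** *Let X and Y be projective R-modules, and suppose that Y⊗R′ ≅ (X⊗R′)⊕Π. Then there is a projective R-module Z with Π ≅ Z⊗R′ and Y ≈ X⊕Z. In particular, X⊗R′ ≅ Y⊗R′ implies X ≈ Y.*

*Proof.* Given a split triple τ = (N,U,W) and n₁, n₂ ∈ N, form
$$\tau^+=(N\oplus R,\ U\oplus K,\ W\oplus K),$$
where φ and ψ send the new basis vectors to (−n₁,a) and (−n₂,b). Then τ⁺/τ = T. Since $j_T$ is invertible, τ⁺ is split and L(τ) → L(τ⁺) is an isomorphism. As ax+by = 1, the image of (0,1) in L(τ⁺) is n₁⊗x + n₂⊗y.

Start with (Y,0,0) and repeat this operation. We obtain split triples τ with dim U = dim W, L(τ) = Y⊗R′ and val(τ) = [Y]. The image of N in Y⊗R′ is an R-submodule containing Y⊗1, and one step adjoins the product of any of its elements with x or with y. Hence this image can be made to contain any given finite set.

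Let θ: X⊗R′ → Y⊗R′ be a left invertible map with cokernel Π. Choose τ so that the image of N contains θ(X⊗1). By projectivity, θ is induced by a map ι: X → N.

The map $(\iota\otimes R',\,j_\tau)$ is injective with cokernel Π, so it is left invertible. By the consequences of Lemma 7.2, ι is left invertible. Thus σ = (N/ιX,U,W) is a triple. It is split, and L(σ) ≅ Π.

Pull a flag of σ back to τ and continue it by a flag of (ιX,0,0). By Lemma 7.6,
$$[Y]=\operatorname{val}(\tau)=\operatorname{val}(\sigma)+[X].$$
Now (7.4), applied to σ, gives Z. If Π = 0, then Z⊗R′ = 0, so Z = 0. ∎

## 8. A non-separative exchange ring

To iterate Proposition 7.7 we must descend homotopies as well as isomorphisms.

**Proposition 8.1.** *Let K be algebraically closed and R quasi-free. Then V(R)/≈ → V(R′)/≈ is injective.*

*Proof.* The algebras R, $R_F$ and R′ are semihereditary, and $(R_F)'=(R')_F$.

Let H be a homotopy over R′ with $H_s\cong X\otimes R'$, for some s ∈ {0,1} and some projective R-module X. Then [H] = [X⊗R′[λ]] in K₀(R′[λ]), so for some k,
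$$H\oplus R'[\lambda]^k\cong(X\oplus R^k)\otimes R'[\lambda].$$
Extend scalars to F and apply Proposition 7.7 to the F-algebra $R_F$. It shows that $H_F$ is induced from a projective $R_F$-module Z with [Z] = [X⊗F] in $K_0(R_F)$.

By Corollary 6.3(2), $Z\cong C_F$ for a homotopy C over R. The modules H and $C\otimes_{R[\lambda]}R'[\lambda]$ are then isomorphic over F. By Corollary 6.3(1), applied to R′, we have $H_t\cong C_t\otimes R'$ for all t ∈ K. Proposition 7.7 gives $C_s\approx X$. So the other end $H_{1-s}$ is induced from $C_{1-s}\approx X$.

Now suppose that X⊗R′ ≈ Y⊗R′. Following a chain of homotopies, we find X′ ≈ X with X′⊗R′ ≅ Y⊗R′. By Proposition 7.7, X′ ≈ Y. ∎

**Theorem 8.2.** *Let K be a field and M a conical monoid with order-unit u ≠ 0. There are an exchange K-algebra S, of cardinality at most ℵ₀ + card K + card M, and an embedding M ⊆ V(S) with u = [S], such that*
$$m\in M,\ z\in V(S),\ m+z\in M\quad\Longrightarrow\quad z\in M.\tag{8.1}$$
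*In particular, the embedding is an order-embedding.*

*Proof.* We may replace K by its algebraic closure.

*The initial algebra.* We use two results of Bergman [Be, Theorems 5.1 and 5.2], valid for algebras over any field. Adjoining a universal idempotent endomorphism of a nonzero projective module P adjoins to V two generators, subject only to having sum [P]. Adjoining a universal isomorphism between nonzero projective modules P and Q imposes exactly the relation [P] = [Q].

For each nonzero m ∈ M, choose m′ ≠ 0 and n with m+m′ = nu, and adjoin to K a universal idempotent n×n matrix. The resulting monoid maps onto M, sending the class of that matrix to m and its complement to m′. By conicality, nonzero elements have nonzero images. For each pair of nonzero elements with the same image, adjoin a universal isomorphism between corresponding direct sums of the generating modules. Since V preserves direct limits, we obtain an algebra R₀ with (V(R₀),[R₀]) ≅ (M,u).

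Idempotent matrices, and isomorphisms between their ranges, lift modulo square-zero ideals. Hence R₀ is quasi-free. The algebra $(R_0)_F$ has the same presentation over F, so $V(R_0)\to V((R_0)_F)$ is an isomorphism.

Thus any homotopy H over R₀ satisfies $H_F\cong X\otimes F$ for some X. Corollary 6.3(1) gives H₀ ≅ X ≅ H₁. So ≈ is equality on V(R₀).

*Finite towers.* Consider R₀ → R₁ → … → R_n, where each step adjoins a universal solution of (7.1) for one element. All these algebras are quasi-free, by Lemma 7.1. By Proposition 8.1, M → V(R_n) is injective.

Moreover, a projective R_n-module whose class comes from K₀(R₀) is induced from R₀. Indeed, by Proposition 7.7 it is induced from a projective $R_{n-1}$-module whose class again comes from K₀(R₀), and we conclude by induction. This proves (8.1) for R_n.

*The limit.* Put S₀ = R₀. Obtain $S_{k+1}$ from $S_k$ by adjoining a universal solution of (7.1) for every $a\in S_k$. Let S be the direct limit. It is an exchange ring of the stated cardinality.

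The algebra S is presented over R₀ by pairs of generators (x,y), and the relations for each pair involve only finitely many pairs from earlier stages. So every finite set of pairs lies in a finite set closed under this dependence. Each such closed set presents a finite tower, and S is the direct limit of these towers. Injectivity and (8.1) pass to the limit. ∎

**Corollary 8.3.** *There is a countable exchange ring S such that S² ≅ S³ and S ≇ S² as right modules. It is not separative. It is directly finite, while M₂(S) is not.*

*Proof.* Apply Theorem 8.2 with K = ℚ to the monoid {0,u,2u} in which 3u = 2u. Then u+u = u+2u = 2u+2u and u ≠ 2u, so separativity fails.

If u+z = u in V(S), then z ∈ M by (8.1), and hence z = 0. So S is directly finite. The equation 2u+u = 2u shows that M₂(S) is not. ∎

## 9. Open problems

Theorem 5.4 answers the following question in the cancellative case. Theorem 8.2 shows that no obstruction can be a property inherited by submonoids.

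**Problem 1.** Is every conical refinement monoid with order-unit isomorphic to V(R) for an exchange ring R?

Our argument needs solutions of (7.1) to lift modulo square-zero ideals. Solutions of axa = a need not lift, so it does not reach the remaining cases of the separativity problem.

**Problem 2.** Can the ring of Corollary 8.3 be chosen regular? Does its three-element monoid embed into V(B) for a C\*-algebra B of real rank 0?

## References

[Ar] P. Ara, *The realization problem for von Neumann regular rings*, arXiv:0802.1872.

[ABCPV] P. Ara, J. Bosa, L. Cantier, E. Pardo, E. Vilalta, *Super adaptable graphs and the realization problem*, arXiv:2609.21420.

[AGOP] P. Ara, K. R. Goodearl, K. C. O'Meara, E. Pardo, *Separative cancellation for projective modules over exchange rings*, Israel J. Math. 105 (1998), 105–137.

[AGOPP] P. Ara, K. R. Goodearl, K. C. O'Meara, E. Pardo, F. Perera, *Regular ring properties degraded through inverse limits*, J. Algebra 664 (2025), 365–397.

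[Be] G. M. Bergman, *Coproducts and some universal ring constructions*, Trans. Amer. Math. Soc. 200 (1974), 33–88.

[BP] L. G. Brown, G. K. Pedersen, *C\*-algebras of real rank zero*, J. Funct. Anal. 99 (1991), 131–149.

[CQ] J. Cuntz, D. Quillen, *Algebra extensions and nonsingularity*, J. Amer. Math. Soc. 8 (1995), 251–289.

[GW] P. Gillibert, F. Wehrung, *From Objects to Diagrams for Ranges of Functors*, Lecture Notes in Math. 2029, Springer, 2011.

[Go] K. R. Goodearl, *Partially Ordered Abelian Groups with Interpolation*, Amer. Math. Soc., 1986.

[GH] K. R. Goodearl, D. E. Handelman, *Tensor products of dimension groups and K₀ of unit-regular rings*, Canad. J. Math. 38 (1986), 633–658.

[Ki] A. D. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994), 515–530.

[Ku] C. Kuratowski, *Sur une caractérisation des alephs*, Fund. Math. 38 (1951), 14–17.

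[La] S. G. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975), 88–110.

[Ni] W. K. Nicholson, *Lifting idempotents and exchange rings*, Trans. Amer. Math. Soc. 229 (1977), 269–278.

[Sc] A. Schofield, *Universal localisations of hereditary rings*, arXiv:0708.0257.

[W98a] F. Wehrung, *Non-measurability properties of interpolation vector spaces*, Israel J. Math. 103 (1998), 177–206.

[W98b] F. Wehrung, *Embedding simple commutative monoids into simple refinement monoids*, Semigroup Forum 56 (1998), 104–129.

[W06] F. Wehrung, *A K₀-avoiding dimension group with an order-unit of index two*, J. Algebra 301 (2006); arXiv:math/0505426.

[W11] F. Wehrung, *Lifting defects for nonstable K₀-theory of exchange rings and C\*-algebras*, arXiv:1101.4803.

[W19] F. Wehrung, *From non-commutative diagrams to anti-elementary classes*, arXiv:1902.00355.

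[Yu] H.-P. Yu, *Stable range one for exchange rings*, J. Pure Appl. Algebra 98 (1995), 105–109.
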